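\documentclass{amsproc}
\usepackage{amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[Three convolutions suffice]{Three convolutions suffice: orbital
measures and moment maps over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a local field of characteristic
zero. When $G$ is compact and simple, a convolution power of an orbital
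measure is known to be either singular or square integrable. Thus doubling
the number of convolutions needed for absolute continuity produces a
continuous density.

In this paper $G$ need not be compact and the orbits, in $G$ or in its Lie
algebra, are arbitrary. We prove that the convolution of any three
absolutely continuous products of orbital measures has a continuous density,
and that three cannot be replaced by two. This follows from a geometric
theorem: the sum, or product, of any three dominant moment maps is flat and
its fibres have rational singularities. As an application we show that the
multiplicity of a $K$-type $\rho$ in an irreducible representation of a
$p$-adic group is $O((\dim\rho)^{1/3})$, whatever the rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over a local field $F$ of
characteristic zero and let $\g$ be its Lie algebra. An orbital measure is a
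smooth, compactly supported measure on an adjoint orbit in $\g(F)$ or on a
conjugacy class in $G(F)$. There are two basic questions about a convolution
of such measures. When does it have a density? And how far is that density
from being continuous?

For compact simple Lie groups both questions have a long history, which
starts with Ragozin \cite{Ra}. Gupta and Hare \cite{GH}, extending Wright's
work \cite{Wr} on type $A_n$, answered the first in the classical Lie
algebras, apart from one family of pairs in type $D_n$. The second is
answered by the $L^2$-singular dichotomy. This was proved for powers of one
orbital measure in \cite{GHS}, \cite{GHAdv} and \cite{HJSY}, and for
arbitrary products in type $A_n$ in \cite{Wr}. It says that an absolutely
continuous product $\nu$ belongs to $L^2$, so that $\nu*\nu$ is continuous.
Remarkably, the number two depends on neither the group nor the orbits.

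The first question is algebraic, so its answer passes to non-compact and
$p$-adic groups. The second is not. By theorems of Aizenbud and Avni
\cite{AA} and Reiser \cite{Re}, continuity over all local fields is governed
by the condition (FRS): the map which adds, or multiplies, the orbits should
be flat, and its fibres should have rational singularities. Glazer and
Hendel \cite{GlH} proved that every dominant morphism into an algebraic group
becomes (FRS) after enough self-convolutions. As they observe, the maps
$x\mapsto x^n$ show that no bound is valid for all morphisms. The explicit
bounds of \cite{GlHS} depend on the singularities of the map. Small, uniform
bounds are known for particular maps, notably for commutators, by the work of
Budur \cite{Bu} and of Herbig, Schwarz and Seaton \cite{HSS}. The latter paper
also gives criteria for the moment map of a linear representation.

In this paper we show that there is a universal bound for orbital measures
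and that its value is three. The convolution of any three absolutely
continuous products of orbital measures is continuous. This holds for every
$G$ and $F$ and for all orbits, closed or not. Two products do not suffice,
even for semisimple orbits in $\mathfrak{sp}_4$, so the $L^2$-singular
dichotomy itself fails outside the compact setting.

The only property of a product of orbits that we use is that it carries a
moment map. We prove that the sum of any three dominant moment maps is (FRS),
and the same for products of group valued moment maps. The varieties involved
need not be affine and no classification is used.

The proof has two parts. First we show that the image of a smooth measure
under a dominant moment map obeys, up to a factor with moments of all orders,
the bound $|D|_{\C}^{-1/2}$ familiar from Harish-Chandra's theory of
characters. Here $D$ is the Weyl discriminant. Then we prove that the triple
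convolution of $|D|_{\C}^{-1/2}$ with itself, cut off to a compact set, is
bounded. We pass from these estimates to rational singularities by means of
Musta\c{t}\u{a}'s jet criterion \cite{Mu}, which was also the tool in
\cite{Bu} and \cite{HSS}.

The second part has a consequence for representations of $p$-adic groups.
Glazer, Gordon and Hendel \cite{GGH} bounded the multiplicity of a $K$-type
$\rho$ by a power of $\dim\rho$, with an exponent that tends to one as the
rank grows. We obtain the exponent $1/3$ in every rank.

Here is the plan of the paper. Section 2 contains notation and the known
results that we need. The main results are stated in Section 3, and Section 4
shows that two convolutions are not enough. The two estimates are established
in Section 5 and are combined in Section 6. Section 7 gives applications.

\section{Notation and Background}

\subsection{Notation}

Throughout, $Y$ denotes either $G$ or $\g$, and $d=\dim G$. We write the group
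law of $Y$ multiplicatively in both cases. Thus, when $Y=\g$, the symbols
$xy$, $x^{-1}$ and $1$ mean $x+y$, $-x$ and $0$. The action of $g\in G$ on $Y$
is written $g\cdot y$. The letters $c$ and $C$ denote non-zero constants which
may change from line to line.

In the rest of this subsection the ground field is $\C$. Let $B=TN$ and
$B^-=TN^-$ be opposite Borel subgroups, $r=\dim T$, $\Phi$ the root system and
$W$ the Weyl group. Let $K$ be a maximal compact subgroup such that $K\cap T$
is maximal compact in $T$. We put
\[
(S,\mathcal N,\mathcal N^-)=(T,N,N^-)\ \text{ if }Y=G,\qquad
(S,\mathcal N,\mathcal N^-)=(\ft,\fn,\fn^-)\ \text{ if }Y=\g .
\]
We fix a faithful representation $V$ of $G$ in which $K$ is unitary, and
regard $Y$ as a subset of $\operatorname{End}V$. The symbol $|\cdot|$ denotes
the operator norm or the usual modulus. We also fix a non-degenerate invariant
symmetric form $\langle\,,\rangle$ on $\g$.

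The Weyl discriminant $D$ is the invariant regular function on $Y$ whose
restriction to $S$ is $\prod_{\alpha\in\Phi}(1-\alpha)$ if $Y=G$ and
$\prod_{\alpha\in\Phi}\alpha$ if $Y=\g$. With $dy$ a Haar measure on $Y$, set
\[
d\sigma(y)=|D(y)|^{-1}\,dy .
\]
The normalized absolute value of $\C$ is the square of the modulus, so this is
$|D|_\C^{-1/2}dy$. Weyl's integration formula reads
\begin{equation}\label{weyl}
\int_Y f\,d\sigma=c\int_S|D(s)|\int_{G/T}f(g\cdot s)\,d\dot g\,ds .
\end{equation}

Given $n\in N$, write $n=kb$ with $k\in K$ and $b\in B^-$, and put
\[
\ell(n)=|\det(\Ad b|_{\fn^-})|=\|\Ad(n)v\|,
\]
where $v$ is a unit vector in the top exterior power of $\fn^-$. The map
$n\mapsto nB^-n^{-1}$ parametrizes almost all Borel subgroups. In this chart
the $K$-invariant probability measure on the flag variety is
$c\,\ell(n)^{-2}dn$. The convergence of Harish-Chandra's $\mathbf c$-function
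integral says that
\begin{equation}\label{GK}
\int_N\ell(n)^{-1-\delta}\,dn<\infty\qquad\text{for every }\delta>0 .
\end{equation}
See \cite[Ch.~I, \S5 and Ch.~IV, \S6]{He}.

We use two standard facts about small values of polynomials. A non-zero
regular function on a smooth irreducible variety has a locally integrable
negative power. Further, let $\mathcal F$ be a finite dimensional normed space
of regular, vector valued functions on $S$ and let $S_1\subseteq S$ be
compact. Then there is $a>0$ such that
\begin{equation}\label{sublevel}
\vol\{s\in S_1:|f(s)|\le t\}\le C\,(t/\|f\|)^a
\qquad(0\ne f\in\mathcal F,\ t>0).
\end{equation}
This follows, for instance, from \cite{CW} after clearing denominators.

\subsection{Orbital measures}

For $y\in Y(F)$, the orbit $O_y=G\cdot y$ is a smooth, locally closed,
geometrically irreducible $F$-subvariety of $Y$.

\begin{definition}
An \textbf{orbital measure} is a non-zero, positive, compactly supported
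measure on $O_y(F)$, for some $y$, which has a smooth density. (Smooth means
locally constant if $F$ is non-archimedean.) An \textbf{orbital product} is a
convolution of finitely many orbital measures on $Y(F)$.
\end{definition}

The invariant orbital measures of compact Lie groups and algebras are
examples. So are the invariant measures on the conjugacy classes of a compact
open subgroup of a $p$-adic group.

An orbital product is the image of a smooth measure under a map
\begin{equation}\label{prod}
O_{y_1}\times\dots\times O_{y_L}\to Y,\qquad(x_1,\dots,x_L)\mapsto x_1\cdots x_L .
\end{equation}
If this map is dominant, it is a submersion outside a proper subvariety and
the product is absolutely continuous. Otherwise the product is supported on a
proper subvariety of $Y$ and is singular.

\begin{remark}\label{transfer}
When $Y=\g$, the map \eqref{prod} is dominant if and only if
$\sum_i\Ad(g_i)[\g,y_i]=\g$ for generic $g_i$. If $y_i$ is semisimple, then
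$[\g,y_i]$ is the orthogonal complement of a Levi subalgebra. Over $\C$, every
Levi subalgebra is conjugate to the centralizer of an element of the compact
form, and $K$ is Zariski dense in $G$. Hence the characterization of absolute
continuity in \cite{GH} applies to semisimple orbits over every $F$.
\end{remark}

\subsection{Moment maps}

Let $M$ be a smooth, irreducible, complex $G$-variety and $\varphi:M\to Y$ an
equivariant morphism. Write $\xi_M(m)=\frac{d}{dt}\exp(t\xi)m|_{t=0}$ for
$\xi\in\g$. Define a $\g$-valued one-form $\vartheta$ on $M$ and an
$\operatorname{End}\g$-valued function $A$ by
\[
\vartheta=d\varphi,\ \ A=1\ \text{ if }Y=\g;\qquad
\vartheta=\varphi^{-1}d\varphi,\ \ A=\tfrac12(1+\Ad\varphi)\ \text{ if }Y=G .
\]
Note that $\vartheta(\xi_M)$ equals $[\xi,\varphi]$ in the first case and
$(\Ad\varphi^{-1}-1)\xi$ in the second.

\begin{definition}
We call $\varphi$ a \textbf{moment map} if $M$ has a $G$-invariant regular
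two-form $\omega$ such that, at every point,

(a) $\omega(\xi_M,v)=\langle A\vartheta(v),\xi\rangle$ for all $\xi\in\g$ and
all tangent vectors $v$;

(b) $\ker\omega\cap\ker\vartheta=0$.
\end{definition}

This covers the moment maps of Hamiltonian varieties, and the group valued
moment maps of Alekseev, Malkin and Meinrenken \cite{AMM} in the complex form
of \cite{Bo}. We will need no condition on $d\omega$. The next lemma is their
fusion construction. We include the verification to fix signs.

\begin{lemma}\label{fusion}
Over $\C$, the map \eqref{prod} is a moment map.
\end{lemma}

\begin{proof}
On a single orbit, (a) defines an invariant two-form and (b) holds because
$\varphi$ is an immersion. It is therefore enough to show that if
$\varphi_1$ and $\varphi_2$ are moment maps, then so is $\varphi_1\varphi_2$
on $M_1\times M_2$. If $Y=\g$, then (a) and (b) force each $\omega_i$ to be
non-degenerate, and we take $\omega=\omega_1+\omega_2$.

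If $Y=G$, put $a=\Ad\varphi_1$ and $b=\Ad\varphi_2$. Then
$\vartheta=b^{-1}\vartheta_1+\vartheta_2$. Set
\[
\omega(v,w)=\omega_1(v_1,w_1)+\omega_2(v_2,w_2)
+\tfrac12\langle\vartheta_1v_1,b\vartheta_2w_2\rangle
-\tfrac12\langle\vartheta_1w_1,b\vartheta_2v_2\rangle .
\]
Substituting $v=\xi_M$ gives
$\frac12\langle(b^{-1}+a)\vartheta_1w_1+(1+ab)\vartheta_2w_2,\xi\rangle$,
which is (a). Now suppose $v\in\ker\omega\cap\ker\vartheta$ and let
$x=\vartheta_1v_1=-b\vartheta_2v_2$. For every $\xi$,
\[
0=\omega((\xi_{M_1},0),v)=\tfrac12\langle(1+a)x,\xi\rangle
-\tfrac12\langle(a-1)x,\xi\rangle=\langle x,\xi\rangle .
\]
Thus $x=0$. Each $v_i$ then lies in $\ker\omega_i\cap\ker\vartheta_i$, so $v=0$.
\end{proof}

\subsection{Rational singularities}

A morphism of smooth varieties in characteristic zero is \textit{(FRS)} if it
is flat and its geometric fibres are reduced with rational singularities. This
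property is insensitive to extension of the ground field. We quote three
results.

\smallskip
\noindent\textbf{(R1)} An (FRS) morphism of smooth varieties over $F$ sends
smooth, compactly supported measures to measures with continuous density. This
is \cite[Thm.~3.4]{AA} for non-archimedean $F$ and the main theorem of
\cite{Re} for $\mathbb R$. The case of $\C$ follows by restriction of scalars.

\smallskip
\noindent\textbf{(R2)} An irreducible, reduced, complex local complete
intersection $X$ has rational singularities if and only if, for each $m\ge1$,
the $m$-jets of $X$ based at singular points form a set of dimension less than
$(m+1)\dim X$ \cite[Thm.~0.1, Prop.~1.4]{Mu}.

\smallskip
\noindent\textbf{(R3)} Let $\mathfrak a$ be a non-zero ideal on a smooth
complex variety $M$. Take a log resolution on which $\mathfrak a$ cuts out
$\sum r_iE_i$ and whose relative canonical divisor is $\sum k_iE_i$. For
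$p\ge1$, the arcs of $M$ along which $\mathfrak a$ has order $p$ are
partitioned into finitely many sets $\mathcal C_\nu$, with $\sum\nu_ir_i=p$.
Here $\mathcal C_\nu$ consists of the images of the arcs having contact
$\nu_i$ with each $E_i$. If it is non-empty, it is a constructible cylinder of
codimension $\sum\nu_i(k_i+1)$ \cite[Thm.~2.1]{ELM}.

\section{Statement of the Main Result}

\begin{theorem}\label{main}
Let $F$ be a local field of characteristic zero.

\textrm{(i)} Let $G$ be a connected reductive group over $F$. If $\nu_1$,
$\nu_2$ and $\nu_3$ are absolutely continuous orbital products on $G(F)$, or
on $\g(F)$, then $\nu_1*\nu_2*\nu_3$ has a continuous density.

\textrm{(ii)} There are two absolutely continuous orbital products on
$\mathfrak{sp}_4(F)$, formed from semisimple orbits, whose convolution does
not have a bounded density.
\end{theorem}

Part (i) will be deduced from the following geometric statement.

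\begin{theorem}\label{geom}
Let $G$ be a connected, complex reductive group and let $Y$ be $G$ or $\g$. If
$\varphi_i:M_i\to Y$, $i=1,2,3$, are dominant moment maps, then
\[
\Psi:M_1\times M_2\times M_3\to Y,\qquad
\Psi(m_1,m_2,m_3)=\varphi_1(m_1)\varphi_2(m_2)\varphi_3(m_3),
\]
is flat and all of its fibres are normal with rational singularities.
\end{theorem}

\begin{remark}
(i) By Theorem \ref{main}(ii) and (R1), the number three is also optimal in
Theorem \ref{geom}.

(ii) It is optimal as a universal constant. For a particular map fewer factors
may do; for example, two commutators suffice \cite{Bu}, \cite{HSS}. We do not
determine the least number for each tuple of orbits.
\end{remark}

\section{Convolutions That Are Not Bounded}

We first show that three factors are needed. The obstruction is that a
determinant becomes a perfect square on a sum of two orbits. In this section
$|\cdot|$ is the normalized absolute value of $F$.

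\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $(\,,)$ be a symplectic form on $F^4$ with symplectic basis
$e_1,f_1,e_2,f_2$, and identify $\mathfrak{sp}_4(F)$ with
$\operatorname{Sym}^2F^4$. The products $uv$ with $(u,v)=1$ form a semisimple
orbit $O$, and $(u,v)\mapsto uv$ is a submersion onto it. In the Lie algebra
of type $B_2=C_2$, every pair of non-zero elements is an absolutely continuous
pair \cite[Thm.~1]{GH}. By Remark \ref{transfer}, the convolution of any two
orbital measures on $O$ is absolutely continuous.

Regarding elements of $\operatorname{Sym}^2F^4$ as symmetric matrices, we have
\[
\det(u_1v_1+u_2v_2)=h^2/16,\qquad\text{where }h=\det(u_1,v_1,u_2,v_2).
\]
Consider the point
\[
u_1=e_1,\quad v_1=f_1,\quad u_2=e_1+f_1,\quad v_2=f_1+e_2
\]
of the manifold $\{(u_1,v_1)=(u_2,v_2)=1\}$. There $h=0$. Also $dh\neq0$, as
one sees by replacing $u_2$ with $(u_2+tf_2)/(1-t)$. The matrix
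$Z=u_1v_1+u_2v_2$ at this point has rank three, so $\det$ is a submersion near
$Z$.

Take a product of two smooth, positive measures which have small supports and
whose densities do not vanish at this point. Its image is an absolutely
continuous orbital product $\nu$ supported near $Z$. Let $E_\varepsilon$ be the
part of the support of $\nu$ on which $|\det|\le\varepsilon$. For small
$\varepsilon$,
\[
\nu(E_\varepsilon)\ge c\,\varepsilon^{1/2}\qquad\text{and}\qquad
\vol(E_\varepsilon)\le C\varepsilon .
\]
If $\nu$ were in $L^2$, the Cauchy--Schwarz inequality would give
$\nu(E_\varepsilon)=o(\varepsilon^{1/2})$. Hence $\nu\notin L^2$.

The reflected measure $\check\nu$ is also an absolutely continuous orbital
product. If $\nu*\check\nu$ had a bounded density, then for a positive
approximate identity $(\phi_j)$ we would have
\begin{equation}\label{l2}
\|\phi_j*\nu\|_2^2\le\|\nu*\check\nu\|_\infty ,
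\end{equation}
and so $\nu\in L^2$. This is a contradiction.
\end{proof}

\section{Proving Continuity -- Main Ideas}

In this section and the next the ground field is $\C$, unless stated
otherwise.

\subsection{Comparison with the discriminant}

Our first estimate replaces an arbitrary dominant moment map by the single
measure $\sigma$. Its proof uses the cross-section of Guillemin and Sternberg
\cite{GS}. In the group case, the density $|\Lambda|$ below is the complex
counterpart of the Liouville volume of \cite{AMW}.

\begin{proposition}\label{compare}
Let $\varphi:M\to Y$ be a dominant moment map, $dm$ a smooth, positive density
on $M$ and $\Omega\subseteq M$ a compact set. Then the image of $1_\Omega\,dm$
under $\varphi$ is $w\sigma$, where $w\in L^q(\sigma)$ for all
$1\le q<\infty$.
\end{proposition}

\begin{proof}
We may assume that $\Omega$ lies in an affine open subset $U$ of $M$. Let
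$M^\circ$ be the set on which $\varphi$ is a submersion, $A$ is invertible and
$D\circ\varphi\ne0$. It is open, dense and $G$-invariant. At its points,
$\omega$ is non-degenerate by (a) and (b), and $\xi\mapsto\xi_M$ is injective
by (a).

\smallskip
\textbf{Step 1: A volume form.}
On $M^\circ$, put $\Lambda=\det\omega/\det A$. This is an invariant, nowhere
vanishing section of the square of the canonical bundle, so $|\Lambda|$ is a
density on the underlying real manifold. We claim that
\begin{equation}\label{liouville}
dm\le C|\Lambda|\quad\text{on }\Omega\cap M^\circ .
\end{equation}
Consider the bundle maps on $M$,
\[
TM\xrightarrow{\ i\ }T^*M\oplus\g\xrightarrow{\ p\ }\g^*,
\]
given by $i(v)=(\omega(\cdot,v),\vartheta v)$ and
$p(\alpha,\eta)(\xi)=\alpha(\xi_M)-\langle A\eta,\xi\rangle$. By (a), $pi=0$.
By (b), $i$ is injective at every point of $M$. On $M^\circ$ the map $p$ is
surjective, so the sequence is exact there.

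In local frames, it follows that each maximal minor of $p$ is $\pm\kappa$ times
the complementary maximal minor of $i$, for one function $\kappa$ on
$M^\circ$. Near any point of $M$ some maximal minor of $i$ is non-zero, so
$\kappa$ is locally bounded on $M$. One pair of complementary minors gives
$\det A=c\,\kappa\det\omega$. This proves \eqref{liouville}.

\smallskip
\textbf{Step 2: A slice.}
The set $Z=M^\circ\cap\varphi^{-1}(S)$ is smooth, non-empty and $T$-invariant.
Let $\fm$ be the sum of the root spaces. For $z\in Z$ we have
$T_zZ=\vartheta^{-1}(\ft)$ and $T_zM=\fm z\oplus T_zZ$. Choose a smooth,
irreducible, locally closed subvariety $\Sigma\subseteq Z$ such that
$T_zZ=\ft z\oplus T_z\Sigma$ at each of its points. Then
\[
\psi:G\times\Sigma\to M,\qquad\psi(g,z)=gz,
\]
is \'etale, and hence dominant. As $\vartheta$ vanishes on $\ft z$, the map
$\varphi:\Sigma\to S$ is a submersion. Denote its fibres by $\Sigma_s$.

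Let $z\in\Sigma_s$. By (a), the spaces $\fm z$ and $T_zZ$ are
$\omega$-orthogonal. By (a) and the formula for $\vartheta(\xi_M)$, the
determinant of $\omega$ on $\fm z$ is $cD(s)\det A$. Here we use that $A$ is
the identity on $\ft$. Also, $\ft z$ is isotropic and
$\omega(\xi_M,v)=\langle\vartheta v,\xi\rangle$ for $\xi\in\ft$ and
$v\in T_z\Sigma$. Therefore $\Sigma_s$ has even dimension $2l$ and, by
$G$-invariance,
\[
\psi^*\Lambda=c\,D(s)\,(dg\wedge ds\wedge\omega^l)^2 .
\]
Let $\lambda_s$ be the measure $|\omega^l\wedge\overline{\omega^l}|$ on
$\Sigma_s$, which is counting measure if $l=0$. We have shown that
\begin{equation}\label{slice}
\psi^*|\Lambda|=c\,|D(s)|\,dg\,ds\,d\lambda_s(z).
\end{equation}

\smallskip
\textbf{Step 3: The fibres of the slice have bounded volume.}
We claim that
\begin{equation}\label{fibre}
\lambda_s\{z\in\Sigma_s:gz\in\Omega\}\le C\qquad\text{for all }g\in G,\ s\in S .
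\end{equation}
Embed $U$ as a closed subvariety of an affine space with coordinates $x_j$. On
$U$ we can write $\omega^l=\sum_Ia_I\,dx_I$, where $I$ ranges over the sets of
$2l$ indices and the $a_I$ are regular. Since $\omega$ is invariant, the
measure in \eqref{fibre} can be computed after translating by $g$. The $a_I$
are bounded on $\Omega$, so it is enough to bound the integral of
$|dx_I\wedge\overline{dx_I}|$ over $g\Sigma_s\cap\Omega$.

The fibres of the morphism
\[
\psi^{-1}(U)\to G\times S\times\C^{2l},\qquad
(g,z)\mapsto(g,\varphi(z),x_I(gz)),
\]
have a bounded number of isolated points, as is true of any morphism of
varieties. By the change of variables formula, the integral is at most this
number times a fixed multiple of the volume of $x_I(\Omega)$. This proves
\eqref{fibre}.

\smallskip
\textbf{Step 4: The torus contributes only logarithms.}
Choose a non-zero regular function $Q$ on $U$ such that $\{Q\ne0\}$ is
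contained in $M^\circ$ and $\psi$ is finite and surjective over it. Scale $Q$
so that $|Q|\le1$ on $\Omega$. Put $\|g\|=\max(|g|,|g^{-1}|)$. Over
$\{Q\neq0\}$, the matrix entries of $g$ and $g^{-1}$ are integral over
$\C[U][1/Q]$. Hence there is $a>0$ such that
\[
\|g\|\le C|Q(gz)|^{-a}\qquad\text{whenever }gz\in\Omega\text{ and }Q(gz)\ne0 .
\]
For $j\ge0$ let $\Omega_j=\{m\in\Omega:2^{-j-1}<|Q(m)|\le2^{-j}\}$ and
$R_j=C2^{aj}$. With a suitable $C$, we have $\|g\|\le R_j$ if $gz\in\Omega_j$.
The sets $\Omega_j$ cover $\Omega$ up to a null set, and
$\vol\Omega_j\le C2^{-\delta j}$ for some $\delta>0$.

For any $g$, the set $\{t\in T:\|gt\|\le R_j\}$ lies in a translate of
$\{t\in T:\|t\|\le R_j^2\}$. Its Haar measure is thus at most $C(1+j)^r$. Using
\eqref{liouville}, \eqref{slice}, \eqref{fibre} and \eqref{weyl}, we obtain,
for every Borel set $E\subseteq Y$,
\[
\vol(\Omega_j\cap\varphi^{-1}E)
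\le C\int_S|D(s)|\int_{\|g\|\le R_j}1_E(g\cdot s)\,dg\,ds
\le C(1+j)^r\sigma(E).
\]
So the image of $1_{\Omega_j}dm$ is $w_j\sigma$, where $w_j\le C(1+j)^r$ and
$\int w_j\,d\sigma\le C2^{-\delta j}$. It follows that
$\|w_j\|_{L^q(\sigma)}\le C(1+j)^r2^{-\delta j/q}$. This is summable in $j$,
and $w=\sum w_j$.
\end{proof}

\subsection{Three Borel subgroups}

The measure $\sigma$ is an average of measures on Borel subgroups or
subalgebras; this is the Grothendieck--Springer map in analytic form. Two
such measures in general position have a bounded convolution. We will show
that the \textit{square root} of the bound is integrable over all relative
positions. That is exactly what is needed for three factors.

\begin{proposition}\label{three}
Let $E\subseteq Y$ be compact. Let $u\ge0$ be a $G$-invariant Borel function on
$Y$ whose restriction to $S$ is locally in $L^4$. Then $\tau=1_Eu\,\sigma$ is a
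finite measure and $\tau*\tau*\tau$ has a bounded density.
\end{proposition}

\begin{proof}
We may assume that $E$ is $K$-invariant. For a Borel subgroup $B_1=kBk^{-1}$,
$k\in K$, let $\beta_{B_1}$ be the image of the measure $1_E(xs)u(s)\,dx\,ds$
on $\mathcal N\times S$ under $(x,s)\mapsto k\cdot(xs)$. It does not depend on
the choice of $k$, and its mass is finite and independent of $B_1$. The
elements $s$ which occur lie in a compact, $W$-invariant set $S_0$.

Use the decomposition $G=KNT$ in \eqref{weyl} and substitute $n\cdot s=xs$.
The real Jacobian of $n\mapsto x$ is $|D(s)|$ times a positive, continuous
function of $s$. Consequently,
\begin{equation}\label{average}
\tau\le C\int\beta_{B_1}\,dB_1 ,
\end{equation}
where $dB_1$ is the invariant probability measure on the flag variety. In
particular, $\tau$ is finite. Put
$\Theta(B_1,B_2)=\|\beta_{B_1}*\beta_{B_2}\|_\infty$. This is a $K$-invariant
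function of the pair.

\smallskip
\textit{Claim:} There is $\delta>0$ such that
$\Theta(B,nB^-n^{-1})\le C\ell(n)^{2-2\delta}$ for all $n\in N$.

\smallskip
Let $B_2=nB^-n^{-1}$. The action of $n$ on $\mathcal NS$ preserves the
coordinate $s$ and the measure $dx\,ds$. Thus $\beta_B$ is the image of
\[
1_E(n\cdot(xs))\,u(s)\,dx\,ds\quad\text{under}\quad(x,s)\mapsto n\cdot(xs).
\]
Write $n=kb$ with $k\in K$ and $b\in B^-$, so that $B_2=kB^-k^{-1}$. The action
of $b$ on $S\mathcal N^-$ preserves the $S$-coordinate and has real Jacobian
$\ell(n)^2$. Thus $\beta_{B_2}$ is at most $C\ell(n)^2$ times the image of
\[
1_E(n\cdot(s'x'))\,u(s')\,ds'\,dx'\quad\text{under}\quad
(s',x')\mapsto n\cdot(s'x').
\]
The product of these two points is $n\cdot(xtx')$, where $t=ss'$ stays in a
compact set. Haar measure on $Y$ is $G$-invariant, and in the coordinates
$xtx'$ it is $dx\,dt\,dx'$ times a positive, continuous function of $t$.
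Therefore the density of $\beta_B*\beta_{B_2}$ at $n\cdot(xtx')$ is at most
\[
C\ell(n)^2\int_Ju(s)u(s^{-1}t)\,ds\le C\ell(n)^2\vol(J)^{1/2},
\]
where $J=\{s\in S_0:s^{-1}t\in S_0,\ n\cdot(xs)\in E\}$. The last step is
H\"older's inequality with exponents $2,4,4$.

If $s_0,s\in J$, then $n\cdot(s_0^{-1}s)\in E^{-1}E$. Hence
\[
\vol(J)\le\vol\{s\in S_0^{-1}S_0:|n\cdot s|\le C\}.
\]
The maps $f_n:s\mapsto n\cdot s$ from $S$ to $\operatorname{End}V$ all belong
to one finite dimensional space of regular functions. Fix a regular
$H\in\ft$. The derivative of $f_n$ at the identity in the direction $H$ is
$\Ad(n)H$, so $\|f_n\|\ge c|\Ad(n)H|$.

Now $n\mapsto\Ad(n)H$ is an isomorphism of varieties from $N$ onto $H+\fn$,
and $\ell^2$ is a polynomial in the real coordinates of $N$. So $\ell(n)$ is
bounded by a constant times a power of $|\Ad(n)H|$. By \eqref{sublevel},
$\vol(J)\le C\ell(n)^{-4\delta}$ for some $\delta>0$. This proves the claim.
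(If $G$ is a torus, there is only one Borel subgroup and the claim just says
that $\Theta$ is finite.)

\smallskip
By the claim, $K$-invariance and \eqref{GK}, for every $B_1$,
\[
\int\Theta(B_1,B_2)^{1/2}\,dB_2\le C\int_N\ell(n)^{1-\delta}\ell(n)^{-2}\,dn=:C_0<\infty .
\]
In a triple convolution we can estimate either of the two adjacent pairs.
Thus
\begin{align*}
\|\beta_{B_1}*\beta_{B_2}*\beta_{B_3}\|_\infty
&\le C\min\bigl(\Theta(B_1,B_2),\Theta(B_2,B_3)\bigr)\\
&\le C\,\Theta(B_1,B_2)^{1/2}\,\Theta(B_2,B_3)^{1/2}.
\end{align*}
Integrate over $B_3$, then over $B_2$, then over $B_1$. By \eqref{average},
$\|\tau*\tau*\tau\|_\infty\le CC_0^2$.
\end{proof}

\section{Proof of the Main Theorem}

Proposition \ref{compare} loses an arbitrarily small amount of integrability.
The weight $u$ in Proposition \ref{three} gains a fixed amount along the
critical values. This difference yields the strict inequality required by
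(R2).

\begin{proof}[Proof of Theorem \ref{geom}]
The closure of the set of critical values of $\varphi_1,\varphi_2,\varphi_3$ is
a proper, closed, $G$-invariant subset of $Y$. It meets $S$ in a proper closed
subset, on which some non-zero, $W$-invariant regular function vanishes.
Extend this function to a $G$-invariant regular function $P$ on $Y$. The
semisimple part of an element lies in the closure of its orbit, so $P$ vanishes
at all the critical values.

Put $M=M_1\times M_2\times M_3$ and $R=\prod_iP\circ\varphi_i$. Then $R\neq0$
and $\Psi$ is a submersion outside $\{R=0\}$. Choose $\eta>0$ so small that
$u=|P|^{-4\eta}$ is locally in $L^4$ on $S$. Fix $y_0\in Y$. Let
$X=\Psi^{-1}(y_0)$ be the scheme theoretic fibre, assumed non-empty, and let
$\mathcal I$ be its ideal.

\smallskip
\textbf{Integrability.}
We claim that
\begin{equation}\label{integrable}
|\Psi-y_0|^{-2t}\,|R|^{-2\eta}\in L^1_{\mathrm{loc}}(M)
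\qquad\text{for all }0<t<d .
\end{equation}
Choose $1<p\le2$ with $pt<d$ and let $q$ be the conjugate exponent. Let
$\Omega_i\subseteq M_i$ be compact, let $w_i$ be given by Proposition
\ref{compare}, and let $E=\bigcup\varphi_i(\Omega_i)$. On $E$ we have
$|P|^{-2p\eta}\le Cu$. By H\"older's inequality for the measure
$\sigma\times\sigma\times\sigma$, the integral of the function in
\eqref{integrable} over $\Omega_1\times\Omega_2\times\Omega_3$ is at most
\[
C\prod_{i=1}^3\|w_i\|_{L^q(\sigma)}
\Bigl(\int_Y|y-y_0|^{-2pt}\,d(\tau*\tau*\tau)(y)\Bigr)^{1/p},
\]
where $\tau=1_Eu\,\sigma$. By Proposition \ref{three}, $\tau*\tau*\tau$ has a
bounded, compactly supported density. As $Y$ has real dimension $2d>2pt$, the
integral is finite. This proves \eqref{integrable}.

Take a log resolution of $\mathcal I\cdot(R)$. Let $a_i$, $b_i$ and $k_i$ be the
multiplicities of $\mathcal I$, $R$ and the relative canonical divisor along
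its divisors $E_i$. Near a general point of $E_i$, \eqref{integrable} says that
$k_i+1>ta_i+\eta b_i$. Letting $t\to d$ gives
\begin{equation}\label{discrepancy}
k_i+1\ge d\,a_i+\eta\,b_i .
\end{equation}

\smallskip
\textbf{Jets.}
Let $m\ge0$. Consider the cylinder of arcs in $M$ along which $\mathcal I$ has
order at least $m+1$ and $R$ has order at least one, and let $\mathcal C$ be one
of its irreducible components. The order of $\mathcal I\cdot(R)$ takes a finite
minimum on $\mathcal C$, attained on a dense, open subcylinder. By (R3), this
subcylinder is covered by finitely many sets $\mathcal C_\nu$ with
$\sum\nu_ia_i\ge m+1$ and $\sum\nu_ib_i\ge1$. By \eqref{discrepancy}, each of
them has codimension
\[
\sum\nu_i(k_i+1)\ge d(m+1)+\eta .
\]
The space of $m$-jets of $M$ has dimension $(m+1)\dim M$. Writing
$n_0=\dim M-d$, we conclude that
\begin{equation}\label{jets}
\dim\{m\text{-jets of }X\text{ based in }\{R=0\}\}<(m+1)\,n_0 .
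\end{equation}

\smallskip
\textbf{Conclusion.}
Locally, $X$ is cut out by $d$ equations, so its components have dimension at
least $n_0$. Outside $\{R=0\}$ it is smooth of dimension $n_0$. By
\eqref{jets} with $m=0$, no component lies in $\{R=0\}$. Thus $X$ is a
generically smooth local complete intersection of pure dimension $n_0$, and
so it is reduced. This holds for every $y_0$, so $\Psi$ is flat.

At a singular point of $X$ the tangent space has dimension at least $n_0+1$.
By \eqref{jets} with $m=1$, the singular locus has dimension at most $n_0-2$.
Hence $X$ is normal and its irreducible components are disjoint. Finally,
\eqref{jets} and (R2) show that each component has rational singularities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Each $\nu_i$ is the image of a smooth, compactly supported measure under a
dominant map $\varphi_i$ of the form \eqref{prod}. The group and these maps are
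defined over a finitely generated subfield of $F$, which we embed in $\C$. By
Lemma \ref{fusion} and Theorem \ref{geom}, the map
$\Psi=\varphi_1\varphi_2\varphi_3$ is (FRS). The measure $\nu_1*\nu_2*\nu_3$ is
the image under $\Psi$ of a smooth, compactly supported measure, so it has a
continuous density by (R1).
\end{proof}

\section{Applications}

\subsection{Consequences of the Main Theorem}

Here is the form of the $L^2$-singular dichotomy that holds over all local
fields of characteristic zero.

\begin{corollary}\label{dichotomy}
An orbital product $\nu$ on $G(F)$ or $\g(F)$ is either singular, or else
$\nu*\nu\in L^2$ and $\nu*\nu*\nu$ is continuous.
\end{corollary}

\begin{proof}
If $\nu$ is not singular, then it and its reflection $\check\nu$ are absolutely
continuous orbital products. By Theorem \ref{main}, both $\nu*\nu*\nu$ and
$\nu*\nu*\check\nu*\check\nu$ are continuous. Now apply \eqref{l2} to
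$\nu*\nu$.
\end{proof}

In particular, let $k$ be the least power of an orbital measure that is
absolutely continuous. Then the least power that is continuous lies between
$k$ and $3k$. In the classical Lie algebras we can be explicit.

\begin{corollary}
Let $\g$ be absolutely simple of type $A_n$, $B_n$, $C_n$ or $D_n$ over $F$, and
let $X_1,\dots,X_L\in\g(F)$ be non-zero and semisimple. Suppose that they can be
divided into three tuples, each of which has the root type of an eligible,
non-exceptional tuple in the sense of \cite{GH}. Then every convolution of
orbital measures on $O_{X_1},\dots,O_{X_L}$ has a continuous density. The
conclusion holds whenever $L\ge3n$, or $L\ge3(n+1)$ in type $A_n$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{main} with Remark \ref{transfer} and \cite[Thm.~1]{GH}.
For the last statement, recall that in the compact form the convolution of any
$n$ non-trivial orbital measures, or $n+1$ in type $A_n$, is absolutely
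continuous; see \cite{GHS} and \cite{GH}.
\end{proof}

Theorem \ref{geom} is not restricted to orbits.

\begin{corollary}
Let $M_1,M_2,M_3$ be smooth, irreducible, complex Hamiltonian $G$-varieties,
each having a point with finite stabilizer. Then the moment map $\Psi$ of
$M_1\times M_2\times M_3$ is (FRS). If the $M_i$ are affine, then
$\Psi^{-1}(0)/\!\!/G$ has rational singularities.
\end{corollary}

\begin{proof}
The moment map of a Hamiltonian variety is a submersion at any point with
finite stabilizer, so Theorem \ref{geom} applies. The last statement follows
from Boutot's theorem \cite{Bt} that quotients by reductive groups preserve
rational singularities.
\end{proof}

For example, this applies to three copies of any symplectic representation
whose generic stabilizer is finite. In the linear case it may be compared
with \cite{HSS}, where conditions are imposed on all the slice
representations.

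\subsection{Multiplicities in representations of $p$-adic groups}

Let $F$ be non-archimedean, $\pi$ an irreducible smooth representation of
$G(F)$ and $\Gamma$ a compact open subgroup. Write $m(\rho)$ for the
multiplicity in $\pi$ of an irreducible representation $\rho$ of $\Gamma$. It is
shown in \cite{GGH} that
\[
m(\rho)\le C(\dim\rho)^{(1-\epsilon)/(1+\epsilon)}
\]
whenever the character of $\pi$ is locally in $L^{1+\epsilon'}$ for some
$\epsilon'>\epsilon$. For generic representations of $GL_n$, this gives the
exponents greater than $(n-2)/(n+2)$. Proposition \ref{three} gives an exponent
that is independent of the group.

\begin{theorem}
With this notation, $\sum_\rho m(\rho)^3/\dim\rho<\infty$. In particular,
$m(\rho)\le C(\dim\rho)^{1/3}$, where $C$ depends only on $\pi$ and $\Gamma$.
\end{theorem}

\begin{proof}
By Harish-Chandra's theorem \cite[Thm.~16.3]{HC}, the character of $\pi$ is a
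locally integrable function $\theta$ with $|\theta|\le C|D|_F^{-1/2}$ on
$\Gamma$. Choose a $\Gamma$-invariant lattice in a faithful representation of
$G$ over $F$, and use the corresponding operator norm. The groups
$\Gamma_\varepsilon=\{g\in\Gamma:\|g-1\|\le\varepsilon\}$ are open and normal in
$\Gamma$, and they have index at most $C\varepsilon^{-d}$ for
$0<\varepsilon<1$. Give $\Gamma$ mass one. The orthogonality relations yield
\[
\sum_{\rho\text{ trivial on }\Gamma_\varepsilon}\frac{m(\rho)^3}{\dim\rho}
=[\Gamma:\Gamma_\varepsilon]\int_{xyz\in\Gamma_\varepsilon}
\theta(x)\theta(y)\theta(z)\,dx\,dy\,dz ,
\]
the integral being over $\Gamma^3$. Put $R=D(x)D(y)D(z)$. It suffices to prove
that
\begin{equation}\label{padic}
\int_{\Gamma^3\cap\{\|xyz-1\|\le\varepsilon\}}|R|_F^{-1/2}\,dx\,dy\,dz\le C\varepsilon^d .
\end{equation}

Let $\mathcal I$ be the ideal of the smooth subvariety $\{xyz=1\}$ of $G^3$.
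Form a log resolution of $\mathcal I\cdot(R)$, defined over $F$, by blowing up
this subvariety and then blowing up only above $\{R=0\}$. Define $a_i,b_i,k_i$
as in Section 6. One divisor, $E_0$, has $(a_0,b_0,k_0)=(1,0,d-1)$, and all the
others have $b_i>0$.

Descend these data to a finitely generated field and embed it in $\C$. Apply
Proposition \ref{three} with $u=|D|^{-2\eta}$, for a small $\eta>0$. It shows
that $|xyz-1|^{-2t}|R|^{-1-2\eta}$ is locally integrable on $G(\C)^3$ for all
$t<d$. As in \eqref{discrepancy}, it follows that
\begin{equation}\label{disc2}
k_i+1\ge d\,a_i+(\tfrac12+\eta)\,b_i .
\end{equation}

The preimage of $\Gamma^3$ in the resolution is compact. So the integral in
\eqref{padic} is bounded by a constant times a finite sum of integrals, over
polydiscs, of the form
\[
\int_{\prod|z_i|_F^{a_i}\le C\varepsilon}\ \prod|z_i|_F^{k_i-b_i/2}\,dz ,
\]
where $z_i$ is a local equation for $E_i$. If $E_0$ occurs in the chart,
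integrate first with respect to $z_0$. If not, use the inequality
$1\le(C\varepsilon/\prod|z_i|_F^{a_i})^d$ on the domain of integration. In both
cases the integral is at most
\[
C\varepsilon^d\int\prod_{i\ne0}|z_i|_F^{k_i-b_i/2-da_i}\,dz .
\]
By \eqref{disc2}, each exponent is at least $\eta b_i-1>-1$. This proves
\eqref{padic}.
\end{proof}

\begin{remark}
We do not know whether the exponent $1/3$ is optimal. Nor have we decided
whether two factors suffice in Theorem \ref{main} for semisimple orbits in
$\mathfrak{gl}_n$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AA} A.~Aizenbud and N.~Avni, \textit{Representation growth and
rational singularities of the moduli space of local systems}, Invent.\ Math.\
\textbf{204}(2016), 245--316.

\bibitem{AMM} A.~Alekseev, A.~Malkin and E.~Meinrenken, \textit{Lie group valued
moment maps}, J.\ Differential Geom.\ \textbf{48}(1998), 445--495.

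\bibitem{AMW} A.~Alekseev, E.~Meinrenken and C.~Woodward,
\textit{Duistermaat--Heckman measures and moduli spaces of flat bundles over
surfaces}, Geom.\ Funct.\ Anal.\ \textbf{12}(2002), 1--31.

\bibitem{Bo} P.~Boalch, \textit{Quasi-Hamiltonian geometry of meromorphic
connections}, Duke Math.\ J.\ \textbf{139}(2007), 369--405.

\bibitem{Bt} J.-F.~Boutot, \textit{Singularit\'es rationnelles et quotients par
les groupes r\'eductifs}, Invent.\ Math.\ \textbf{88}(1987), 65--68.

\bibitem{Bu} N.~Budur, \textit{Rational singularities, quiver moment maps, and
representations of surface groups}, Int.\ Math.\ Res.\ Not.\ (2021),
11782--11817.

\bibitem{CW} A.~Carbery and J.~Wright, \textit{Distributional and $L^q$ norm
inequalities for polynomials over convex bodies in $\mathbb R^n$}, Math.\ Res.\
Lett.\ \textbf{8}(2001), 233--248.

\bibitem{ELM} L.~Ein, R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \textit{Contact loci
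in arc spaces}, Compos.\ Math.\ \textbf{140}(2004), 1229--1244.

\bibitem{GGH} I.~Glazer, J.~Gordon and Y.I.~Hendel, \textit{Integrability and
singularities of Harish-Chandra characters}, arXiv:2312.01591.

\bibitem{GlH} I.~Glazer and Y.I.~Hendel, \textit{On singularity properties of
convolutions of algebraic morphisms -- the general case}, arXiv:1811.09838.

\bibitem{GlHS} I.~Glazer, Y.I.~Hendel and S.~Sodin, \textit{Integrability of
pushforward measures by analytic maps}, arXiv:2202.12446.

\bibitem{GS} V.~Guillemin and S.~Sternberg, \textit{Symplectic techniques in
physics}, Cambridge Univ.\ Press, Cambridge, 1984.

\bibitem{GHAdv} S.K.~Gupta and K.E.~Hare, \textit{$L^2$-singular dichotomy for
orbital measures of classical compact Lie groups}, Adv.\ Math.\
\textbf{222}(2009), 1521--1573.

\bibitem{GH} S.K.~Gupta and K.E.~Hare, \textit{Characterizing the absolute
continuity of the convolution of orbital measures in a classical Lie algebra},
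Canad.\ J.\ Math.\ \textbf{68}(2016), 841--875.

\bibitem{GHS} S.K.~Gupta, K.E.~Hare and S.~Seyfaddini, \textit{$L^2$-singular
dichotomy for orbital measures of classical simple Lie algebras}, Math.\ Zeit.\
\textbf{262}(2009), 91--124.

\bibitem{HJSY} K.E.~Hare, D.~Johnstone, F.~Shi and M.~Yeung,
\textit{$L^2$-singular dichotomy for exceptional Lie groups and algebras}, J.\
Aust.\ Math.\ Soc.\ \textbf{95}(2013), 362--382.

\bibitem{HC} Harish-Chandra, \textit{Admissible invariant distributions on
reductive $p$-adic groups}, University Lecture Series 16, Amer.\ Math.\ Soc.,
Providence, R.I., 1999.

\bibitem{He} S.~Helgason, \textit{Groups and geometric analysis}, Academic
Press, Orlando, 1984.

\bibitem{HSS} H.-C.~Herbig, G.W.~Schwarz and C.~Seaton, \textit{When does the
zero fiber of the moment map have rational singularities?}, arXiv:2108.07306.

\bibitem{Mu} M.~Musta\c{t}\u{a}, \textit{Jet schemes of locally complete
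intersection canonical singularities}, Invent.\ Math.\ \textbf{145}(2001),
397--424.

\bibitem{Ra} D.~Ragozin, \textit{Central measures on compact simple Lie groups},
J.\ Func.\ Anal.\ \textbf{10}(1972), 212--229.

\bibitem{Re} A.~Reiser, \textit{Pushforwards of measures on real varieties under
maps with rational singularities}, arXiv:1807.00079.

\bibitem{Wr} A.~Wright, \textit{Sums of adjoint orbits and $L^2$-singular
dichotomy for $SU(m)$}, Adv.\ Math.\ \textbf{227}(2011), 253--266.
\end{thebibliography}
\end{document}
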